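\documentclass[11pt]{amsart}
\usepackage{mathptmx,amsthm,amsmath,amssymb,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\vl}{{\vec{\lambda}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bB}{\mathbf{B}}

\begin{document}

\title{Rotation-Invariant Basis Webs for $\SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Webs are planar graphs that encode invariants in tensor products of fundamental
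representations of $\SL_n$. Fontaine constructed web bases for all $n$ that are
unitriangular with respect to the Satake basis, but they depend on a base point.
Rotation-invariant web bases have been known for $n\leq4$ and in Pl\"ucker degree
two. We construct one for every $n$ and every boundary. It is a basis over
$\Z[q,q^{-1}]$, and it is unitriangular with respect to both the Satake basis and
the dual canonical basis, for an order that is itself invariant under rotation.
The construction assigns a matroid to each component of the Satake fibre and
builds a web from the boundary inwards, with this matroid as its center.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to strengthen the main theorem of \cite{Fon} by
constructing a rotation-invariant basis of webs for
$$\Inv(\vl)=\mathrm{Hom}_{\SL_n}\bigl(\C,\textstyle\bigwedge^{\lambda_1}\C^n
\otimes\cdots\otimes\bigwedge^{\lambda_m}\C^n\bigr).$$
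Here $0<\lambda_j<n$, and $\lambda_1+\cdots+\lambda_m=nd$ for an integer $d$, since
the space is zero otherwise. A \emph{web} is a trivalent graph in a disk whose
directed edges are labelled by fundamental representations. A web $w$ with
boundary $\vl$ determines a vector $\Psi(w)\in\Inv(\vl)$, and a vector $\Psi_q(w)$
in the corresponding invariant space for $U_q(\mathfrak{sl}_n)$. Turning the disk
by one boundary point corresponds to the cyclic shift $\rho$ of the tensor factors.
A family of web bases is \emph{rotation-invariant} if $\rho$ permutes its vectors
up to sign.

For $n=2$ the crossingless matchings form such a basis, and for $n=3$ so do
Kuperberg's non-elliptic webs \cite{Kup}. Web bases for all $n$ were given by
Westbury \cite{Wes} for the standard representation and its dual, and for arbitrary
$\vl$ by Fontaine \cite{Fon}, Mackaay \cite{Mac}, Elias \cite{Eli} and Bo et al.\
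\cite{Bo}. These constructions use a base point and do not give rotation-invariant
bases. For $n=4$, Hagemeyer \cite{Hag} obtained a basis that is triangular at all
base points, and Gaetz, Pechenik, Pfannerer, Striker and Swanson \cite{G1} obtained
a rotation-invariant one. For $d=2$ and any $n$, a rotation-invariant basis is due
to Fraser \cite{Fra}; see also \cite{G2}. An approach to higher rank through
hourglass plabic graphs is described in \cite{Pec}. To our knowledge the general
case has been open for every $n\geq5$.

The geometric Satake correspondence identifies $\Inv(\vl)$ with the top homology of
the \emph{Satake fibre} $F(\vl)$, a variety of polygons in the affine Grassmannian
\cite{MV,FKK}. The classes $[Z]$ of its irreducible components form the
\emph{Satake basis}. Rotation of polygons induces a bijection $Z\mapsto\rho Z$ on
components, which is promotion on the rectangular tableaux that index them
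\cite{FK}. Fontaine's theorem provides a web basis that is unitriangular with
respect to the Satake basis. Put $\cA=\Z[q,q^{-1}]$. We prove the following.

\begin{theorem}\label{thm:main}
For every $n\geq2$ and every $\vl$ there are webs $w_Z$, indexed by the components
$Z$ of $F(\vl)$, and a partial order $\prec$ on the components, preserved by
rotation, with these properties.
\begin{enumerate}
\item $\Psi(w_Z)=\pm[Z]+\sum_{Z'\prec Z}c_{Z,Z'}[Z']$ with $c_{Z,Z'}\in\Z$.
\item $\rho\,\Psi_q(w_Z)=\pm\Psi_q(w_{\rho Z})$, and likewise for $\Psi$.
\item The vectors $\Psi_q(w_Z)$ form an $\cA$-basis of the $\cA$-span of all webs
with boundary $\vl$. The change of basis to the dual canonical basis is triangular
for $\prec$, with units of $\cA$ on the diagonal.
\end{enumerate}
\end{theorem}

It follows that tensor products of arbitrary irreducible representations also have
rotation-invariant web bases (Corollary~\ref{cor:clasp}). A simplification that
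minimizes the number of vertices preserves the theorem and returns Kuperberg's
basis when $n=3$ (Corollary~\ref{cor:sl3}).

The difficulty lies in the components fixed by some rotation. Their webs must be
symmetric, and components with different symmetries must fit into one triangular
order. To handle this we attach to $Z$ a function $p_Z$ on the $d$-subsets of
$\Z/m$ and show that it is a tropical Pl\"ucker vector. Its minimizers form a
matroid. This matroid prescribes the shape of an annulus along the boundary of
$w_Z$, and it determines the remaining core up to web relations. Neither step
refers to a base point.

Several tools are borrowed. Our ladders are monomials of the kind used in string
parametrizations of canonical bases and, for webs, in \cite{Mac,Eli}. Necklaces and
bounded affine permutations come from \cite{Pos,KLS}. Sums of lattices were studied
as tropical convex hulls in \cite{JSY} and related to $\SL_3$ webs in \cite{Akh}.
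Tropical Pl\"ucker coordinates parametrize rectangular tableaux in \cite{RW}, and
they are related to $\SL_3$ webs in \cite{EL}.

We do not give a local test for basis webs comparable to non-ellipticity, and we do
not identify our basis with that of \cite{G1}. Also, $\prec$ is not the order on
Littelmann paths used in \cite{Fon}. Whether that order can be achieved at all base
points at once for $n\geq5$ is not decided here.

\section{A geometric interpretation of ladders}

For $m=2$ the basis is a single edge, so assume $m\geq3$. Note that $0<d<m$.

\subsection{Webs and ladders}

We use the web calculus of Cautis, Kamnitzer and Morrison \cite{CKM}, normalized as
in \cite{Mac}. Edges labelled $0$ or $n$ are allowed and are to be erased. We omit
tags, so web vectors and identities between them are understood up to sign. A
\emph{rung} with label $k\geq0$ between neighbouring strands is the web
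$$\begin{tikzpicture}[scale=0.7]
\draw[->] (0,0) node[below] {$x-k$} -- (0,2) node[above] {$x$};
\draw[->] (2,0) node[below] {$y+k$} -- (2,2) node[above] {$y$};
\draw[->] (2,0.8) -- (0,1.2) node[midway,above] {$k$};
\end{tikzpicture}$$
On strands $i$ and $i+1$ we denote it by $E_i^{(k)}$, and its mirror image by
$F_i^{(k)}$. Merging and splitting of strands are associative. For $0<i<m$ the
rungs satisfy the relations of the divided powers in quantum $\mathfrak{gl}_m$
\cite{CKM}. In particular they satisfy the Verma identity
\begin{equation}\label{eq:verma}
E_i^{(a)}E_{i+1}^{(a+c)}E_i^{(c)}=E_{i+1}^{(c)}E_i^{(a+c)}E_{i+1}^{(a)}.
\end{equation}
Our strands are arranged cyclically, so we also allow $i=0$.

Let $\bi=(i_1,\ldots,i_l)$ be a word in $\Z/m=\{0,\ldots,m-1\}$. A \emph{ladder on
$\bi$} consists of $m$ strands joining the boundary of the disk to its center,
together with rungs $E_{i_1}^{(k_1)},\ldots,E_{i_l}^{(k_l)}$, listed from the
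boundary inwards. All labels lie in $[0,n]$, and the innermost label of each strand
is $0$ or $n$. Thus a ladder is a web.

It is convenient to record the labels by \emph{heights}. Extend $\vl$ periodically,
and define $h^0_j$ for $j\in\Z$ by $h^0_0=0$ and $h_j^0-h^0_{j-1}=\lambda_j$. Obtain
$h^r$ from $h^{r-1}$ by subtracting $k_r$ from the entries with $j\equiv i_r$. After
$r$ rungs the strand labels are $\lambda^r_j=h^r_j-h^r_{j-1}$. Given $\vl$ and
$\bi$, the ladder $w$ is determined by
$$\eta(w)=(h^1_{i_1},\ldots,h^l_{i_l})\in\Z^l.$$
We compare such vectors coordinatewise.

\subsection{Polygons in the affine Grassmannian}

Let $\cO=\C[[t]]$ and $\cK=\C((t))$. The degree of an $\cO$-lattice in $\cK^n$ is
its relative dimension with respect to $\cO^n$. Thus $\deg tL=\deg L-n$ and
$\deg(L+L')+\deg(L\cap L')=\deg L+\deg L'$. A \emph{polygon} of type $\vl$ is a
sequence of lattices $P=(L_j)_{j\in\Z}$ with
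$$tL_j\subseteq L_{j-1}\subseteq L_j,\qquad \dim L_j/L_{j-1}=\lambda_j,\qquad
L_{j+m}=t^{-d}L_j.$$
The Satake fibre $F(\vl)$ consists of the polygons with $L_0=\cO^n$. All its
components have dimension $\delta(\vl)=\frac12\sum_{j=1}^m\lambda_j(n-\lambda_j)$
\cite{FKK}. These definitions also make sense when some $\lambda_j$ is $0$ or $n$.

We shall move the normalization from one vertex to the next. A scheme of
configurations with $L_0$ fixed is a homogeneous bundle over a Grassmannian, whose
fibre is the scheme with both $L_0$ and $L_1$ fixed. The same holds with $L_1$ fixed
instead. The two Grassmannians have equal dimension and the structure groups are
connected. Hence the change preserves smoothness, dimension, irreducible components
and the general values of $\mathrm{GL}_n(\cK)$-invariant functions. In particular it
defines the rotation $\rho Z$ of a component, as in \cite{FK}.

Fontaine, Kamnitzer and Kuperberg associate to a web $w$ a configuration scheme
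$Q(w)$ with a boundary map $\pi:Q(w)\to F(\vl)$. A configuration assigns a lattice,
up to scaling, to each face, and adjacent faces have the relative position given by
the edge between them. For a ladder, a configuration is a sequence of polygons
$P^r=(L_j^r)$, $0\leq r\leq l$, such that $P^0\in F(\vl)$, $\deg L^r_j=h^r_j$,
$L^r_{i_r}\subseteq L^{r-1}_{i_r}$, and $L^r_j=L_j^{r-1}$ for $j\not\equiv i_r$. The
map $\pi$ records $P^0$.

\begin{theorem}[\cite{FKK}]\label{thm:fkk}
The vector $\Psi(w)$ is an integer combination of the classes of the components
contained in $\pi(Q(w))$. Suppose that a component $Z$ has a dense open subset $U$,
meeting no other component, such that $\pi^{-1}(U)$ is smooth and maps bijectively
to $U$. Then the coefficient of $[Z]$ is $\pm1$.
\end{theorem}

Indeed, by \cite[Theorem 1.3 and Section 4]{FKK}, $\Psi(w)=\pi_*c(w)$, where $c(w)$
is an intersection product of smooth correspondences whose intersection is $Q(w)$.
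It is the fundamental class wherever $Q(w)$ is smooth of the expected dimension
$\delta(\vl)$. This is also the criterion used in \cite[Section 2]{Fon}. The vertices
of \cite{FKK} agree up to sign with those of \cite{CKM} at $q=1$, since by geometric
Satake over $\Z$ \cite{MV} both generate the same lattice of rank one.

\subsection{Ladders from components}

A \emph{profile} is a function $a:\Z\to\Z$ with $a(x)-a(x-1)\in\{0,1\}$ and
$a(x+m)=a(x)+d$. Up to an additive constant it is determined by the $d$-subset
$I(a)=\{x\in\Z/m: a(x)>a(x-1)\}$. Profiles are closed under pointwise minimum and
maximum. For a polygon $P$ put $L_a=\sum_{x\in\Z}t^{a(x)}L_x$. The summands are
periodic in $x$, so this is a lattice, and
\begin{equation}\label{eq:lattice}
L_{a+1}=tL_a,\qquad L_{\min(a,b)}=L_a+L_b,\qquad L_{\max(a,b)}\subseteq L_a\cap L_b.
\end{equation}
For a component $Z$, let $h_Z(a)$ be the degree of $L_a$ at a general point of $Z$.
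By semicontinuity it is the largest value of $\deg L_a$ on $Z$.

A \emph{necklace} is a sequence of profiles $\bb=(b_j)_{j\in\Z}$ such that
$b_{j+m}=b_j-d$ and each $b_{j-1}-b_j$ is the indicator function of a set
$X_j\subseteq\Z/m$. Every residue then lies in exactly $d$ of the sets
$X_1,\ldots,X_m$. The \emph{initial necklace} $\bb^0$ is given by $b^0_j(j)=0$ and
$I(b_j^0)=\{j+1,\ldots,j+d\}$. It has $X_j=[j,j+d)$ and $L_{b^0_j}=L_j$. Intervals
are intervals of integers, reduced modulo $m$ where appropriate.

Define $\tau_i$ on polygons and on necklaces by the replacements
$$L_j\mapsto L_{j-1}+tL_{j+1},\qquad b_j\mapsto\min(b_{j-1},b_{j+1}+1)\qquad
(j\equiv i).$$
On the sets $X_j$ it acts by
\begin{equation}\label{eq:sort}
(X_i,X_{i+1})\mapsto(X_i\cap X_{i+1},\,X_i\cup X_{i+1}).
\end{equation}
Given a word $\bi$, write $\bb^r=\tau_{i_r}\cdots\tau_{i_1}\bb^0$. By
\eqref{eq:lattice}, the $j$-th vertex of $\tau_{i_r}\cdots\tau_{i_1}P$ is $L_{b^r_j}$.
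Call $\bi$ \emph{complete} if every $X_j$ of $\bb^l$ is empty or all of $\Z/m$. Every
word ending in
$$\bi_0=(1,\ldots,m-1,\;1,\ldots,m-2,\;\ldots,\;1)$$
is complete. Indeed, for each $x$ this word sorts the sequence of zeros and ones
recording which of $X_1,\ldots,X_m$ contain $x$, and the sorted sequence does not
depend on $x$.

For a complete word $\bi$, the numbers $h_Z(b^r_j)$ are the heights of a ladder on
$\bi$. We denote it by $w_\bi(Z)$ and put $\eta_\bi(Z)=\eta(w_\bi(Z))$.

\begin{lemma}\label{lem:contain}
Let $w$ be a ladder on a complete word $\bi$. Every configuration of $w$ satisfies
$L^r_j\supseteq L_{b_j^r}$, where the right side is formed from $P^0$. Consequently
$Z\subseteq\pi(Q(w))$ implies $\eta_\bi(Z)\leq\eta(w)$.
\end{lemma}

\begin{proof}
For $r=0$ equality holds. For $i=i_r$, the polygon $P^r$ satisfies
$L^r_i\supseteq L^{r-1}_{i-1}+tL^{r-1}_{i+1}$. Apply induction and
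\eqref{eq:lattice}, and then take degrees.
\end{proof}

\begin{proposition}\label{prop:ladder}
Let $\bi$ be complete and let $Z$ be a component of $F(\vl)$.
\begin{enumerate}
\item The vector $\eta_\bi(Z)$ determines $Z$.
\item For each $r$, the rational map $\tau_{i_r}\cdots\tau_{i_1}$ takes $Z$
dominantly to a component of $F(\vl^r)$, up to the choice of normalization.
\item $\Psi(w_\bi(Z))$ is $\pm[Z]$ plus an integer combination of classes $[Z']$ with
$Z'\neq Z$ and $\eta_\bi(Z')\leq\eta_\bi(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w=w_\bi(Z)$. Let $Y^r$ be the scheme of partial configurations
$(P^r,\ldots,P^l)$, with one vertex of $P^r$ fixed, that satisfy the open conditions
$P^u=\tau_{i_u}P^{u-1}$ for all $u>r$. It is nonempty, because a general point of $Z$
gives such a configuration. We show by descending induction that $Y^r$ is smooth and
irreducible of dimension $\delta(\vl^r)$. The scheme $Y^l$ is a point.

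Put $i=i_r$, $k=k_r$ and $(x,y)=(\lambda^{r-1}_i,\lambda^{r-1}_{i+1})$, and fix a
vertex other than the $i$-th. The map $Y^{r-1}\to Y^r$ lands in the open set on which
$L^r_i$ equals $A=L^r_{i-1}+tL^r_{i+1}$. There $A'=t^{-1}L^r_{i-1}\cap L^r_{i+1}$
satisfies
\begin{equation}\label{eq:AA}
tA'\subseteq A\subseteq A',\qquad \deg A+\deg A'=\deg L^r_{i-1}+\deg L^r_{i+1}.
\end{equation}
So $A'/A$ is a vector bundle of rank $y-x+2k$, and choosing $L_i^{r-1}$ means
choosing a $k$-plane in it. Hence $Y^{r-1}$ is a Grassmann bundle over this open set.
Its fibres have dimension $k(y-x+k)=\delta(\vl^{r-1})-\delta(\vl^r)$, which completes
the induction.

The map $Y^r\to F(\vl^r)$ is injective, so its image is dense in a component. For
$r=0$ this component is $Z$, and $Y^0$ depends only on $\eta(w)$. This proves (1).
The maps $Y^{r-1}\to Y^r$ are dominant, which proves (2).

Let $U\subseteq Z$ be the open set of points that lie on no other component and at
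which every $\deg L_{b^r_j}$ has its general value. Over $U$ the inclusions of
Lemma~\ref{lem:contain} are equalities. Thus $\pi^{-1}(U)$ is open in $Y^0$ and maps
bijectively to $U$. Now (3) follows from Theorem~\ref{thm:fkk} and
Lemma~\ref{lem:contain}.
\end{proof}

\section{Annular Diagrams}

Any single complete word gives a web basis, by Proposition~\ref{prop:ladder}. To
obtain rotation invariance we let the word depend on the component.

\subsection{Necklaces of matroids}

Let $M$ be a matroid of rank $d$ on $\Z/m$, regarded as its set of bases. For
$j\in\Z$ put $k=j+d$, and define a profile $b^M_j$ by
$$b_j^M(x)=d-\rk(x,k]\qquad(k-m\leq x\leq k).$$
The set $I(b^M_j)$ is the basis found by the greedy algorithm from $k$ downwards.
Since a basis meets $(x,k]$ in at most $\rk(x,k]$ elements, $b_j^M$ is the least
profile $a$ with $I(a)\in M$ and $a(k)=d$. It follows that
\begin{equation}\label{eq:max}
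a=\max_{1\leq j\leq m}\bigl(b^M_j+a(j+d)-d\bigr)\qquad\text{whenever }I(a)\in M,
\end{equation}
because the $j$-th term is at most $a$ and agrees with $a$ at $j+d$.

For $k-m\leq x<k$ we have $b^M_{j-1}(x)-b^M_j(x)=\rk(x,k]-\rk(x,k)$. Thus $\bb^M$ is a
necklace with $X_j=[f(j),j+d)$, where $f(j)$ is the largest $y\leq k$ such that $k$
lies in the span of $[y,k)$. We have $f(j+m)=f(j)+m$ and
\begin{equation}\label{eq:bounded}
j+d-m\leq f(j)\leq j+d.
\end{equation}
Every integer lies in exactly $d$ of the intervals $[f(j),j+d)$, $j\in\Z$. So at each
integer as many of these intervals begin as end, and $f$ is a bijection of $\Z$.
Counting lengths gives $\sum_{j=1}^m(f(j)-j)=0$. Hence $f=f_M$ belongs to the affine
symmetric group, with its Coxeter generators $s_i$, $i\in\Z/m$. Up to conventions,
$\bb^M$ and $f_M$ are the Grassmann necklace and the bounded affine permutation of
\cite{Pos,KLS}.

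\begin{lemma}\label{lem:reach}
If $f_M=s_{i_1}\cdots s_{i_r}$ is a reduced expression, then
$\tau_{i_r}\cdots\tau_{i_1}\bb^0=\bb^M$.
\end{lemma}

\begin{proof}
If $g$ satisfies \eqref{eq:bounded} and $g(i)>g(i+1)$, then $gs_i$ satisfies
\eqref{eq:bounded} too. So every prefix $g$ of the expression satisfies it. We claim
that the necklace reached by the prefix $g$ has $X_j=[g(j),j+d)$ and $b_j(j+d)=d$.
This holds for the identity.

Let the next letter be $i$, and put $k=i+d$. Then $g(i)<g(i+1)$, and the bounds for
$gs_i$ give $g(i+1)\leq k$ and $g(i)\geq k+1-m$. So $X_i$ and $X_{i+1}$ lie in the
interval $[g(i),k+1)$, of length at most $m$. By \eqref{eq:sort} they become
$[g(i+1),k)$ and $[g(i),k+1)$, as required. The profile $b_i$ changes only on
$X_i\setminus X_{i+1}$, which does not contain $k$. This proves the claim. Finally,
the sets $X_j$ and the values $b_j(j+d)$ determine a necklace.
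\end{proof}

We single out a reduced word. If $f$ is not the identity, its descent set
$D=\{i:f(i)>f(i+1)\}$ is a nonempty proper subset of $\Z/m$. Let
$S=\{i\in D: i-1\notin D\}$. This set is nonempty and contains no two adjacent
elements. Write $f=f'\prod_{i\in S}s_i$, where lengths add, and continue with $f'$.
For $f=f_M$, call the resulting word $\bi(M)$. It is well defined up to the order of
the commuting letters in each block, and that order does not affect the resulting
webs. Rotating $M$ rotates $\bi(M)$.

\subsection{The center of a component}

For a component $Z$ define
$$p_Z(a)=h_Z(a)+\frac nm\sum_{x=1}^m a(x).$$
Then $p_Z(a+1)=p_Z(a)$, so $p_Z$ may be viewed as a function of $I(a)$. Let $\mu(Z)$
be its minimum. The set $M(Z)$ of $d$-subsets attaining the minimum is the
\emph{center} of $Z$. Rotating $Z$ rotates $p_Z$ and adds a constant that depends
only on $\vl$. Hence it rotates the center.

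\begin{lemma}\label{lem:plucker}
Let $x_1,x_2,x_3,x_4\in\Z/m$ be distinct and in cyclic order, and let $S$ be a
$(d-2)$-subset avoiding them. Write $p_{uv}=p_Z(S\cup\{x_u,x_v\})$. Then
$$p_{13}+p_{24}=\min(p_{12}+p_{34},\;p_{23}+p_{14}).$$
\end{lemma}

\begin{proof}
Consider the matroid whose bases are the six sets $S\cup\{x_u,x_v\}$. Its profiles
are the sums of a fixed function counting the elements of $S$ and a profile of rank
two on the four points $x_u$. Up to constants and repetitions, its necklace consists
of four profiles $c_0,c_1,c_2,c_3$, belonging to the pairs $12,23,34,14$. Normalize
them to correspond to the initial necklace on four points. A direct check for
$(d,m)=(2,4)$ shows that $e=\min(c_0,c_2+1)$ and $e'=\min(c_1,c_3+1)$ belong to the
pairs $13$ and $24$, and that
\begin{equation}\label{eq:linear}
e+e'=c_0+c_2=c_1+(c_3+1).
\end{equation}

Take a general point of $Z$ and put $K_u=L_{c_u}$. These lattices form a
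quadrilateral, with $K_4=t^{-2}K_0$. Apply Lemma~\ref{lem:reach} and
Proposition~\ref{prop:ladder}(2), after appending $\bi_0$ to the word, and erase the
edges whose set $X_j$ is empty or full. We find that the quadrilateral is a general
point of a component of its own Satake fibre.

Both $K_1$ and $tK_3$ lie between $A=K_0+tK_2=L_e$ and $A'=t^{-1}K_0\cap K_2$.
Replacing $K_1$ by any lattice of the same degree between $A$ and $A'$ gives another
quadrilateral. These quadrilaterals form an irreducible family through a point that
lies on only one component, so they all lie on that component. As
$\deg(K_1+tK_3)$ is largest at a general point, the subspaces $K_1/A$ and $tK_3/A$ of
$A'/A$ are in general position. Since $L_{e'}=K_1+tK_3$, this says
$$\deg L_{e'}=\min(\deg K_1+\deg tK_3-\deg A,\;\deg A').$$
As in \eqref{eq:AA}, $\deg A+\deg A'=\deg K_0+\deg K_2$. Therefore
$$h_Z(e)+h_Z(e')=\min\bigl(h_Z(c_1)+h_Z(c_3+1),\;h_Z(c_0)+h_Z(c_2)\bigr).$$
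By \eqref{eq:linear}, passing from $h_Z$ to $p_Z$ adds the same number to all three
sums.
\end{proof}

\begin{proposition}\label{prop:center}
The center $M(Z)$ is a matroid. The profiles $a$ with $I(a)\in M(Z)$ are closed under
minimum and maximum.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:plucker}, the minimum of $p_{12}+p_{34}$, $p_{13}+p_{24}$ and
$p_{14}+p_{23}$ is always attained at least twice. For a real function on $d$-subsets
with this property, every face of the induced lower-hull subdivision of the
hypersimplex is a matroid polytope \cite[Proposition 2.2]{Spe}. The minimizers are
the vertices of such a face. Next, \eqref{eq:lattice} gives
$$p_Z(\min(a,b))+p_Z(\max(a,b))\leq p_Z(a)+p_Z(b).$$
If $a$ and $b$ are minimizers, both terms on the left must equal $\mu(Z)$.
\end{proof}

\subsection{Flat cores}

Let $M=M(Z)$, and let $\bj$ be any word for which the concatenation $\bi(M)\bj$ is
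complete. The ladder $w_{\bi(M)\bj}(Z)$ consists of an \emph{annulus}, given by
$\bi(M)$, and a \emph{core}, given by $\bj$. By Lemma~\ref{lem:reach} the core begins
at the necklace $\bb^M$. By Proposition~\ref{prop:center}, all profiles obtained from
$\bb^M$ by the operations $\tau_i$ are minimizers. On these profiles
$h_Z(a)=\mu(Z)-\frac nm\sum_{x=1}^m a(x)$. So in the core a strand with set $X$ has
label $\frac nm|X|$, and the rung performing \eqref{eq:sort} has label
$\frac nm|X_i\setminus X_{i+1}|$. In particular these numbers are integers.

The next statement is an analogue of Postnikov's theorem on moves between reduced
plabic graphs \cite{Pos}, and of the square move of \cite{G1,G2}. We prove it
directly.

\begin{proposition}\label{prop:core}
Up to sign, the vector $\Psi_q$ of the core does not depend on $\bj$.
\end{proposition}

\begin{proof}
Erase the strands whose set is empty or full. If one of $X_i,X_{i+1}$ is of this
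kind, $\tau_i$ either does nothing or exchanges the two sets, and its rung disappears
on erasing. The remaining $N$ sets of $\bb^M$ form a cyclic list of arcs $[u_r,v_r)$,
$r\in\Z$, with the following properties. The $v_r$ are increasing, the $u_r$ are a
permutation of the $v_r$, we have $0<v_r-u_r<m$, and increasing $r$ by $N$ adds $m$
to both endpoints.

Consider two consecutive arcs in any such list. If $u_r>u_{r+1}$, the first is
contained in the second and \eqref{eq:sort} does nothing. Suppose $u_r<u_{r+1}$.
Because every left endpoint is also a right endpoint,
\begin{equation}\label{eq:window}
u_{r+1}\leq v_r\qquad\text{and}\qquad u_r\geq v_{r+1}-m.
\end{equation}
So \eqref{eq:sort} exchanges $u_r$ and $u_{r+1}$. After erasing any empty or full arc
we have a list of the same kind. Call this a \emph{move} at $r$. A move decreases
$\sum|X|(m-|X|)$, and every nonempty list admits a move, since $u_{r+N}>u_r$. A core
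is a sequence of moves ending at the empty list. Conversely, every sequence of moves
has integer labels, because its profiles arise from $\bb^M$ by minima and constant
shifts and are therefore minimizers.

We show that all sequences of moves ending at the empty list give the same vector,
by induction on $\sum|X|(m-|X|)$. It suffices to show that two different first moves
can be continued to reach the same list by equal webs. Moves involving four different
strands commute. If $N=2$, either move produces a single edge. So assume $N\geq3$, and
that the moves involve three consecutive arcs
$$X=[u,v),\qquad X'=[u',v'),\qquad X''=[u'',v''),\qquad u<u'<u''.$$
By \eqref{eq:window}, either $u''\leq v$ or $u''=v'$. Likewise, either $u\geq v''-m$ or
$u=v'-m$. The two equalities cannot both hold, since $u\not\equiv u''\pmod m$. This
leaves three cases. Call the moves on the first two and on the last two arcs
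\emph{left} and \emph{right}.

\emph{Case 1: $u''\leq v$ and $u\geq v''-m$.} The sequences left, right, left and
right, left, right both lead to $[u'',v),[u',v'),[u,v'')$, and no arc is erased while
it is still needed for a move. Put $a=\frac nm(u'-u)$ and $c=\frac nm(u''-u')$. The
rung labels are $a,a+c,c$ in the first sequence and $c,a+c,a$ in the second. The webs
agree by \eqref{eq:verma}.

\emph{Case 2: $u''=v'$ and $u\geq v''-m$.} Here $X''$ is disjoint from $X\cup X'$. We
may move left and then merge $X\cup X'$ with $X''$. Alternatively, we may merge $X'$
with $X''$ and then make the move involving $X$. Both sequences lead to
$[u',v),[u,v'')$. Both webs split $X\setminus X'$ off $X$ and merge it with $X'$ and
$X''$, so they agree by associativity.

\emph{Case 3: $u''\leq v$ and $u=v'-m$.} Here the complement $X^c=[v,v')$ lies in
$X'\cap X''$. We may move left, erase the full arc $X\cup X'$, and make the move on
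$X\cap X'$ and $X''$. Alternatively, we may move right and then left. Both sequences
lead to $[u'',v),[u',v'')$. Both webs split $X'$ into the three pieces $X^c$,
$[u'',v)$ and $X'\setminus X''$, cap the first against $X$, and merge the last with
$X''$. They differ only in the order of the two splittings, so they agree by
associativity.
\end{proof}

\subsection{Diagrams from components}

We now define the basis webs:
$$w_Z=w_\bi(Z),\qquad\text{where }\bi=\bi(M(Z))\,\bi_0.$$
Let $\Sigma(Z)=\sum_r\bigl(p_Z(b^r_{i_r})-\mu(Z)\bigr)$, the sum being over the letters
of $\bi(M(Z))$. Declare $Z'\prec Z$ when
$$\bigl(\mu(Z'),-|M(Z')|,\Sigma(Z')\bigr)<\bigl(\mu(Z),-|M(Z)|,\Sigma(Z)\bigr)$$
in lexicographic order. Rotation shifts $\mu$ by a constant and preserves the other
two entries, so it preserves $\prec$.

\begin{lemma}\label{lem:order}
Let $\bi=\bi(M(Z))\,\bi_0$. If $Z'\neq Z$ and $\eta_\bi(Z')\leq\eta_\bi(Z)$, then
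$Z'\prec Z$.
\end{lemma}

\begin{proof}
Put $M=M(Z)$. Each profile $b^r_j$ is either initial or a constant shift of some
$b^u_{i_u}$. Hence $p_{Z'}\leq p_Z$ on all these profiles. They include the necklace
$\bb^M$, on which $p_Z=\mu(Z)$. So $\mu(Z')\leq\mu(Z)$, and we are done unless equality
holds.

If it holds, every $b^M_j$ minimizes $p_{Z'}$. Then \eqref{eq:max} and
Proposition~\ref{prop:center} give $M\subseteq M(Z')$, and we are done unless
$M(Z')=M$.

In that case $p_{Z'}=p_Z$ on the core. By Proposition~\ref{prop:ladder}(1) we have
$\eta_\bi(Z')\neq\eta_\bi(Z)$, so one of the inequalities in the annulus is strict.
Since $Z$ and $Z'$ use the same word, $\Sigma(Z')<\Sigma(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
Part (1) follows from Proposition~\ref{prop:ladder}(3) and Lemma~\ref{lem:order}. The
rotation of the diagram $w_Z$ is the ladder of $\rho Z$ on the rotated word. That word
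is $\bi(M(\rho Z))$ followed by a rotation of $\bi_0$. So the rotated diagram has the
same annulus as $w_{\rho Z}$. By Proposition~\ref{prop:core} the two cores have the
same vector up to sign. This proves (2).
\end{proof}

If $m$ and $n$ are coprime, integrality of $\frac nm|X|$ forces every core to be empty.
Rotation then permutes the diagrams themselves.

\section{Webs as a basis over $\Z[q,q^{-1}]$}

We first prove an analogue of Proposition~\ref{prop:ladder} for the dual canonical
basis, and then match the two index sets.

Let $\bh=(h_j)$ range over the integer sequences with $0\leq h_j-h_{j-1}\leq n$ and
$h_{j+m}=h_j+nd$. Let $W_\bh$ be a copy of the quantum invariant space, over $\C(q)$,
with labels $h_j-h_{j-1}$. Put $W=\bigoplus W_\bh$, and let $\bB$ be the union of the
dual canonical bases of the summands. The rung $E_i^{(k)}$ raises $h_j$ by $k$ for
$j\equiv i$, and $F_i^{(k)}$ lowers it by $k$.

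Fix $h_0$ and put $v=-q^{-1}$. By quantum skew Howe duality \cite{CKM}, the sum of the
corresponding $W_\bh$ is the irreducible $U_v(\mathfrak{gl}_m)$-module of highest
weight $(n^d,0^{m-d})$. Under this identification $\bB$ is its canonical basis
\cite[Section 4]{Mac}; append zero labels to reach the setting used there. Rotation
permutes the dual canonical bases up to units of $\cA$
\cite[Section 28.2]{Lus}, \cite{KK}. We may therefore apply the standard properties of
canonical bases to each $i\in\Z/m$, after a rotation and a rescaling by units if
$i=0$. Write $\varphi_i$ and $\tilde f_i$ for the usual crystal data, and put
$\sigma_ib=\tilde f_i^{\,\varphi_i(b)}b$. The properties we need are these
\cite[Section 5]{Ka1}, \cite[Theorem 22.1.7]{Lus}.
\begin{enumerate}
\item[(B1)] $E_i^kW$ is spanned by the $b\in\bB$ with $\varphi_i(b)\geq k$.
\item[(B2)] Let $\varphi_i(b)=k$. The coefficient of $b$ in $E_i^{(k)}b'$ is $1$ for
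$b'=\sigma_ib$ and $0$ for every other $b'\in\bB$. The pair $(k,\sigma_ib)$ determines
$b$, and $\sigma_ib$ occurs in $F_i^kb$.
\item[(B3)] The matrices of $E_i$ and $F_i$ have entries in $\mathbb{N}[v,v^{-1}]$.
\end{enumerate}
For $i\neq j$ the operators $E_i$ and $F_j$ commute up to sign on each $W_\bh$, since a
rotation makes both indices nonzero.

Call a subspace $A\subseteq W$ \emph{closed} if it is spanned by a subset of $\bB$ and
is stable under every $F_j$. The next lemma is modelled on Kashiwara's treatment of
Demazure modules \cite{Ka2}.

\begin{lemma}\label{lem:demazure}
If $A$ is closed, then $D_iA=\sum_{k\geq0}E_i^kA$ is closed, and it is spanned by the
$b\in\bB$ with $\sigma_ib\in A$.
\end{lemma}

\begin{proof}
Stability under the $F_j$ follows from the commutation relations. Suppose that $b$
occurs in $E_i^kb_0$ with $b_0\in\bB\cap A$, and put $u=\varphi_i(b)$. By (B2) and
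(B3), $\sigma_ib$ occurs in $F_i^uE_i^kb_0$. The $\mathfrak{sl}_2$ relation places this
vector in $A+E_iW$. Since $\varphi_i(\sigma_ib)=0$, property (B1) gives
$\sigma_ib\in A$.

Conversely, let $\sigma_ib\in A$ and $k=\varphi_i(b)$. By (B1) and (B2),
$E_i^{(k)}\sigma_ib$ is $b$ plus a combination of basis elements $b'$ with
$\varphi_i(b')>k$. The first paragraph shows that $\sigma_ib'\in A$ for each of them.
Descending induction on $k$ gives $b\in D_iA$.
\end{proof}

Let $\bB(\vl)$ be the basis of $W_{h^0}$, and let $\bi$ be a word ending in $\bi_0$. For
$b\in\bB(\vl)$, let $\eta_\bi(b)\in\Z^l$ have as its $r$-th entry the height $h_{i_r}$ of
$\sigma_{i_r}\cdots\sigma_{i_1}b$. Since $\bi_0$ is a reduced word for the longest
element of $S_m$, the last of these elements is a lowest weight vector \cite{Ka2}. Its
labels are $0$ and $n$. So $\eta_\bi(b)$ describes a ladder $w_\bi(b)$, and by (B2) it
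determines $b$.

\begin{lemma}\label{lem:canonical}
If $b$ occurs in $\Psi_q(w)$ for a ladder $w$ on $\bi$, then $\eta_\bi(b)\leq\eta(w)$.
The coefficient of $b$ in $\Psi_q(w_\bi(b))$ is a unit of $\cA$.
\end{lemma}

\begin{proof}
Fix $r$, and let $A$ be the sum of the $W_\bh$ with $h_{i_r}\leq\eta(w)_r$. It is closed,
and $\Psi_q(w)\in D_{i_1}\cdots D_{i_r}A$. By Lemma~\ref{lem:demazure}, every $b$ that
occurs satisfies $\sigma_{i_r}\cdots\sigma_{i_1}b\in A$. This is the first assertion.
The second follows by applying (B2) once for each rung.
\end{proof}

The comparison below follows the idea of the uniqueness theorem for crystals of
perfect bases \cite{BK}.

\begin{lemma}\label{lem:compare}
There is a bijection $Z\mapsto b_Z$ from the components of $F(\vl)$ to $\bB(\vl)$ such
that $\eta_\bi(b_Z)=\eta_\bi(Z)$ for every word $\bi$ ending in $\bi_0$.
\end{lemma}

\begin{proof}
Specialize to $q=1$ and fix $\bi$. For $\eta\in\Z^l$, let $U_\eta$ be the span of the
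ladders $w$ on $\bi$ with boundary $\vl$ and $\eta(w)\leq\eta$. By
Lemma~\ref{lem:contain}, Theorem~\ref{thm:fkk} and Proposition~\ref{prop:ladder},
$U_\eta$ has the basis $\{[Z]:\eta_\bi(Z)\leq\eta\}$. By Lemma~\ref{lem:canonical} it
also has the basis $\{b:\eta_\bi(b)\leq\eta\}$. Comparing dimensions for all $\eta$ shows
that the two injective maps $\eta_\bi$ have the same image. This gives a bijection for
which the matrix expressing the Satake basis in $\bB(\vl)$ is triangular.

The determinant of an invertible triangular matrix has exactly one nonzero term in its
expansion over permutations. Our bijection is the one that indexes this term. The
matrix does not depend on $\bi$, so neither does the bijection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Take $\bi=\bi(M(Z))\,\bi_0$. By Lemma~\ref{lem:compare}, $w_Z=w_\bi(b_Z)$. By
Lemmas~\ref{lem:canonical} and \ref{lem:order}, $\Psi_q(w_Z)$ is a unit multiple of
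$b_Z$ plus a combination of the $b_{Z'}$ with $Z'\prec Z$. Every web vector has
coefficients in $\cA$ with respect to $\bB(\vl)$, because the vertices are defined over
$\cA$ and $\bB(\vl)$ is part of an $\cA$-basis of the integral tensor product. Hence the
$\Psi_q(w_Z)$, the set $\bB(\vl)$ and the set of all web vectors have the same $\cA$-span.
\end{proof}

Lemma~\ref{lem:compare} also makes the construction combinatorial. Every profile occurs,
up to a constant, in the necklace of a matroid with one basis. So $p_Z$, and with it
$w_Z$, can be computed from the crystal element $b_Z$ by the operators $\sigma_i$.

Now let $\nu_1,\ldots,\nu_s$ be arbitrary nonzero dominant weights. Write each as a sum
of fundamental weights in weakly increasing order, and let $\vl$ be the concatenation
of these $s$ blocks. Call $i$ \emph{internal} if strands $i$ and $i+1$ are consecutive
within one block. Projecting each block to its top summand $V_{\nu_u}$ turns a web into
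a \emph{clasped web}.

\begin{corollary}\label{cor:clasp}
Consider the components $Z$ on which generically $L_i=L_{i-1}+tL_{i+1}$ for all internal
$i$. Their clasped webs $w_Z$ form a $\C(q)$-basis of the invariants of
$V_{\nu_1}\otimes\cdots\otimes V_{\nu_s}$. These bases are permuted, up to sign, by the
cyclic shift of the $s$ factors.
\end{corollary}

\begin{proof}
Apply skew Howe duality to one block. Its quotient by the images of the internal $E_i$
is the multiplicity space of the lowest weight given by its labels, and this is
$V_{\nu_u}$. So the kernel of the projection on invariants is
$W_{h^0}\cap\sum E_iW$, with the sum over internal $i$. By (B1) the quotient has as a
basis the $b_Z$ with $\varphi_i(b_Z)=0$ for all internal $i$. By
Lemma~\ref{lem:compare}, applied to a word beginning with $i$, this is the stated
condition on $Z$. The corresponding principal submatrix in
Theorem~\ref{thm:main}(3) is triangular and invertible. The condition on $Z$ is
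compatible with rotation by a block, so Theorem~\ref{thm:main}(2) gives the last
assertion.
\end{proof}

\section{Agreement with Earlier Work}

\subsection{$\SL_2$}
Every $\SL_2$ web is a crossingless matching together with some circles. A circle
multiplies the web vector by $\pm2$, so Theorem~\ref{thm:main}(1) excludes circles. The
$w_Z$ are therefore exactly the crossingless matchings.

\subsection{$\SL_3$}
The non-elliptic webs are in a rotation-equivariant bijection with the components, and
the web $K_Z$ belonging to $Z$ has coefficient $\pm1$ on $[Z]$
\cite[Theorems 1.4 and 1.5]{FKK}. We do not claim that $w_Z=K_Z$. The relation is as
follows.

\begin{proposition}\label{prop:sl3}
For $n=3$, the vector $\Psi_q(w_Z)$ is a unit multiple of $\Psi_q(K_Z)$ plus an
$\cA$-combination of the $\Psi_q(K_{Z'})$ with $Z'\prec Z$.
\end{proposition}

\begin{proof}
Reduce $w_Z$ by Kuperberg's circle, digon and square relations. A configuration of a
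web produced by one of these relations extends to a configuration of the original web,
since we need only supply a lattice for the removed face. For a circle or a digon, use
any edge or triangle of the building, of the right type, through the given vertex or
edge. For a square, two opposite neighbouring faces have the same lattice. The other
two give two points or two lines of the projective plane at that lattice, and we choose
a common line or point.

Thus every $K_{Z'}$ produced satisfies
$Z'\subseteq\pi(Q(K_{Z'}))\subseteq\pi(Q(w_Z))$. By Lemmas~\ref{lem:contain} and
\ref{lem:order}, $Z'\preceq Z$. The change of basis is therefore triangular over $\cA$.
Its inverse has entries in $\cA$ by Theorem~\ref{thm:main}(3), so its diagonal entries
are units.
\end{proof}

For any $n$, call a web \emph{admissible for $Z$} if two conditions hold. Its vector is
a unit multiple of $\Psi_q(w_Z)$ plus an $\cA$-combination of the $\Psi_q(w_{Z'})$ with
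$Z'\prec Z$. Moreover, this vector is fixed up to sign by every rotation that fixes $Z$.
The web $w_Z$ is admissible. For one $Z$ in each rotation orbit choose an admissible web
with the fewest vertices, and take its rotations for the rest of the orbit.

\begin{corollary}\label{cor:sl3}
The resulting webs satisfy Theorem~\ref{thm:main}. For $n=3$ they are the non-elliptic
webs.
\end{corollary}

\begin{proof}
The first assertion follows from the definition and the rotation invariance of $\prec$.
For $n=3$, Proposition~\ref{prop:sl3} shows that $K_Z$ is admissible and that it occurs
in the reduction of every admissible web. An admissible web contains no circle, since a
circle contributes a non-unit factor. The digon and square relations decrease the number
of vertices. So $K_Z$ is the only admissible web with the fewest vertices.
\end{proof}

\section{Specialization to $\SL_5$}

We illustrate the construction for $n=5$ and $\vl=(2,2,2,2,2)$. Here $d=2$, and the
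invariant space has dimension $6$. The function $p_Z$ is constant on the pairs
$\{i,i+1\}$; subtract this constant. Then
$$y_i=p_Z(\{i,i+2\})=1-\dim L_i/(L_{i-1}+tL_{i+1})\in\{-1,0,1\},$$
and Lemma~\ref{lem:plucker} reads $y_i+y_{i+1}=\min(0,y_{i+3})$. The solutions are $y=0$
and the five rotations of $(y_0,\ldots,y_4)=(1,-1,0,0,-1)$. Since $p_Z$ determines $Z$,
these correspond to the six components.

For $y=(1,-1,0,0,-1)$ the center is $M=\{\{1,3\},\{1,4\}\}$. Its permutation has values
$(f(1),\ldots,f(5))=(-1,3,5,1,7)$, and $\bi(M)=(1,2,4,0,3)$. Going inwards, the strand
labels are
$$22222\to04222\to01522\to01504\to41500\to41050.$$
The core is a single edge, and $w_Z$ is a tree with three vertices. Its five rotations
are five of the basis webs.

For $y=0$ the center is the uniform matroid and the annulus is empty. The labels in the
core begin
$$22222\to13222\to11422\to11152,$$
after which the strands labelled $1,1,1,2$ merge. This diagram has no rotational
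symmetry. Proposition~\ref{prop:core} shows that its vector is nevertheless fixed by
rotation up to sign, and it is the sixth element of the basis.

\end{document}
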